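\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[text={6in,8.2in},centering]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hh}{\mathsf{h}}

\title[Sharp stability of nearly integrable systems]{Sharp stability time at every confinement radius for analytic quasi-convex nearly integrable systems}
\author{Claude}
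\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every analytic quasi-convex integrable Hamiltonian with $n\ge3$ degrees of freedom, we determine the shortest time in which a perturbation of size $\epsilon$ can move the actions by a distance $\rho$, up to a constant factor in its logarithm. This gives all possible pairs of Nekhoroshev exponents. In particular, the time exponent $\frac1{2(n-2)}$ is attained.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$, and let
\[
H(\theta,I)=h(I)+f(\theta,I),\qquad \theta\in\T^n=(\R/2\pi\Z)^n,\quad I\in\R^n,
\]
be real analytic, with $|f|\le\epsilon\ll1$. Nekhoroshev \cite{Nek77} proved that for steep $h$ there are $a,b>0$ such that all orbits satisfy
\begin{equation}\label{eq:nek}
|I(t)-I(0)|\le C\epsilon^b\quad\text{for}\quad |t|\le\exp(C^{-1}\epsilon^{-a}).
\end{equation}
For quasi-convex $h$, the values $a=b=\frac1{2n}$ are due to Lochak and Neishtadt \cite{Loc92,LN92} and to P\"oschel \cite{Pos93}. Bounemoura and Marco \cite{BM11} observed that a drifting orbit has to cross a simple resonance, and obtained $a=\frac{1-2b}{2(n-1)}$ for $0\le b\le\frac1{2n}$. J.~Zhang and K.~Zhang \cite{ZZ17} showed that a fast orbit also has to approach a double resonance, and obtained
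\[
a=\frac{1-8b}{2(n-2)},\qquad 0<b<\frac1{2n+4}.
\]
To our knowledge, these are the best estimates available.

Upper bounds on $a$ come from the instability discovered by Arnold \cite{Arn64}. For particular integrable Hamiltonians, Bessi \cite{Bes96,Bes97} ($n=3,4$) and K.~Zhang \cite{Zha11} ($n\ge5$) constructed orbits with diffusion time $\exp(C\epsilon^{-1/(2(n-2))})$; see also \cite{LM05}. These results leave open whether the exponent $\frac1{2(n-2)}$ is attained, how the best $a$ depends on $b$, and whether the answer depends on $h$.

We answer the three questions. For every quasi-convex $h$, and for $a>0$ and $0\le b\le\frac12$, the estimate \eqref{eq:nek} holds for all small perturbations \emph{if and only if}
\begin{equation}\label{eq:exp}
a\le\begin{cases}
\dfrac{1-2b}{2(n-2)}, & 0\le b\le\dfrac1{2(n-1)},\\[3mm]
\dfrac1{2(n-1)}, & \dfrac1{2(n-1)}\le b\le\dfrac1{n-1},\\[3mm]
\dfrac{1-2b}{2(n-3)}, & \dfrac1{n-1}<b\le\dfrac12.
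\end{cases}
\end{equation}
Here $b=0$ stands for a small radius independent of $\epsilon$, and the last case is empty when $n=3$. For example, with three degrees of freedom all orbits keep their actions within $C\sqrt\epsilon$ for a time $\exp(C^{-1}\epsilon^{-1/4})$.

The stability proof builds on the crossing argument of \cite{BM11}, and on the idea of \cite{ZZ17} to combine it with a normal form away from resonances. We replace the single normal form by a sequence of them, defined along nested pieces of the orbit. The process must stop at a double resonance, and the growth of its order is more than compensated by the decay of the remainder. For small radii, we run the same argument inside the resonance lattice of a nearby periodic torus. The instability proof uses Arnold's mechanism and Bessi's variational method, with a perturbation chosen at random so that no explicit Melnikov integral is needed.

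Section~\ref{sec:main} states the theorems and reduces them to three propositions. Sections~\ref{sec:trap}--\ref{sec:stab} deal with stability, and Section~\ref{sec:diff} with diffusion.

\section{Formulation of the main results}\label{sec:main}

We use the Euclidean (or Hermitian) norm for all vectors, including integer ones, and write $\hat k=k/|k|$. For $D\subset\R^n$, set
\[
V_rD=\{I\in\C^n:\operatorname{dist}(I,D)<r\},\qquad
V_{r,s}D=\{\theta:\max_i|\operatorname{Im}\theta_i|<s\}\times V_rD.
\]
A real analytic function $h$ on $V_rD$ is called \emph{$(l,m,M)$-regular} if $|\nabla h|,|\nabla^2h|\le M$ on $V_rD$, and if at every real point
\[
|\nabla h|\ge l,\qquad \nabla^2h\,v\cdot v\ge m|v|^2\quad\text{whenever }|\nabla h\cdot v|\le l|v|.
\]
Our standing assumption is that $h$ is $(l,m,M)$-regular on $V_{r_0}B$, where $B=B(0,R)$ and $M\ge1$. This is the usual quasi-convexity assumption. An \emph{$\epsilon$-perturbation} is a real analytic $f$ with $|f|\le\epsilon$ on $V_{r_0,s_0}B$. Along an orbit we write $\omega(t)=\nabla h(I(t))$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $\cM=(n,R,r_0,s_0,l,m,M)$ and may change from line to line.

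Put $\mu=\sqrt\epsilon$. For $\mu\le\rho\le1$, define
\[
Q_1=\mu^{-\frac1{n-1}},\qquad Q_2=(\rho/\mu)^{\frac1{n-2}},\qquad Q_3=(\rho/\mu)^{\frac1{n-3}},
\]
with $Q_3=\infty$ if $n=3$. Let $\cQ(\epsilon,\rho)$ be the median of these numbers. As $Q_2\le Q_3$,
\[
\cQ(\epsilon,\rho)=\max\{Q_2,\min\{Q_1,Q_3\}\}=\min\{Q_3,\max\{Q_1,Q_2\}\}.
\]

\begin{thm}\label{thm:stab}
There is $C=C(\cM)$ such that, if $C\sqrt\epsilon\le\rho\le C^{-1}$ and $f$ is an $\epsilon$-perturbation, then every orbit of $h+f$ with $I(0)\in B(0,R/2)$ satisfies
\[
|I(t)-I(0)|<\rho\quad\text{for}\quad|t|\le\exp\big(C^{-1}\cQ(\epsilon,\rho)\big).
\]
\end{thm}

\begin{thm}\label{thm:inst}
For every $h$ satisfying the standing assumption, there is $C=C(h,\cM)$ with the following property. If $C\sqrt\epsilon\le\rho\le C^{-1}$, there are an $\epsilon$-perturbation $f=f(\theta)$ and an orbit of $h+f$ with $I(0)\in B(0,R/2)$ such that
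\[
|I(T)-I(0)|\ge\rho\quad\text{for some}\quad 0<T\le\epsilon^{-1/2}\exp\big(C\cQ(\epsilon,\rho)\big).
\]
\end{thm}

\begin{rmk}
Since $|\dot I|\le C\epsilon$, a drift of $\rho$ also takes a time at least $c\epsilon^{-1/2}$. So the logarithm of the shortest drift time is comparable to $\cQ(\epsilon,\rho)+|\log\epsilon|$ in the whole range. Taking for $\rho$ a constant multiple of $\epsilon^b$ gives \eqref{eq:exp}. We make no attempt to optimize the constants.
\end{rmk}

The theorems follow from three propositions. The constant $c_0=c_0(\cM)$ is fixed in Lemma~\ref{lem:conf}.

\begin{prop}\label{prop:large}
Let $C_1=C_1(\cM)$ be large enough. Suppose that
\[
Q\ge C_1,\qquad \rho Q\ge1,\qquad C_1\mu Q^{n-2}\le\rho\le C_1^{-1}.
\]
Then for every $\epsilon$-perturbation, every orbit with $I(0)\in B(0,R/2)$ satisfies $|I(t)-I(0)|<\rho$ for $|t|\le e^{c_0Q}$.
\end{prop}

\begin{prop}\label{prop:small}
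For $C_1=C_1(\cM)$ large enough, the same conclusion holds if
\[
Q\ge C_1,\qquad C_1\mu Q^{n-1}\le1,\qquad C_1\mu Q^{n-3}\le\rho\le C_1^{-1}.
\]
\end{prop}

\begin{prop}\label{prop:diff}
There is $C_2=C_2(h,\cM)$ with the following property. Suppose that $Q\ge C_2$, that $C_2\mu\le\rho\le C_2^{-1}$, and that either
\[
\text{\rm(a)}\ \ Q^{-1}\le\rho\le\mu Q^{n-2},\qquad\text{or}\qquad
\text{\rm(b)}\ \ n\ge4\ \text{ and }\ \rho\le\mu Q^{n-3}.
\]
Then for some $C_2\epsilon$-perturbation $f(\theta)$, an orbit with $I(0)\in B(0,R/2)$ has $|I(T)-I(0)|\ge\rho/C_2$ at some time $0<T\le\mu^{-1}e^{C_2Q}$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:stab} and~\ref{thm:inst}]
If $C$ is large and $C\mu\le\rho\le C^{-1}$, then $Q_1,Q_2,Q_3$ are all large. Note that $\rho Q_2=(Q_2/Q_1)^{n-1}$. If $Q_2\ge C_1Q_1$, then $\cQ=Q_2$, and Proposition~\ref{prop:large} applies with $Q=Q_2/C_1$. Otherwise $\cQ\le C_1\min\{Q_1,Q_3\}$, and Proposition~\ref{prop:small} applies with $Q=\min\{Q_1,Q_3\}/C_1$. This proves Theorem~\ref{thm:stab}.

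Multiplying $\epsilon$ and $\rho$ by constants changes $\cQ$ by a bounded factor. So for Theorem~\ref{thm:inst} it suffices to obtain the conclusion of Proposition~\ref{prop:diff} with $Q=\cQ$. If $\cQ=Q_3$, we use case (b). If $\cQ=\max\{Q_1,Q_2\}$, we use case (a), with $\rho$ replaced by $\max\{\rho,Q_1^{-1}\}=\mu\cQ^{n-2}$.
\end{proof}

\section{Stability near a resonance}\label{sec:trap}

This section recasts the resonant stability lemma and the covering lemma of \cite{Pos93} in a pointwise form. The use of the energy for confinement goes back to \cite{BG86}.

From now on, \emph{regular} means $(l/2,m/2,2M)$-regular. A subspace $E\subset\R^n$ is \emph{rational} if it is spanned by integer vectors. We write $P_E$ for the orthogonal projection onto $E$, and $|E|\ge1$ for the covolume of $E\cap\Z^n$ in $E$.

\begin{lem}\label{lem:convex}
Let $h'$ be regular near the real segment $[I,I+v]$. If $|v|\le c$ and $|h'(I+v)-h'(I)|\le\frac m8|v|^2$, then
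\[
\nabla h'(I)\cdot v\le-\tfrac m8|v|^2,\qquad \nabla h'(I+v)\cdot v\ge\tfrac m8|v|^2.
\]
\end{lem}

\begin{proof}
Let $\phi(\tau)=h'(I+\tau v)$. On $[0,1]$, the mean value theorem gives $|\dot\phi|\le(\frac m8+2M)|v|^2\le\frac l2|v|$. Hence $\ddot\phi\ge\frac m2|v|^2$. Now apply Taylor's formula at $0$ and at $1$.
\end{proof}

We quote P\"oschel's normal form for a domain consisting of one point. His weighted Fourier norm of width $s_0/4$ is bounded by a constant times the supremum norm of width $s_0/2$, which gives the following statement.

\begin{lem}[\cite{Pos93}, Normal Form Lemma]\label{lem:pos}
Let $h'+f'$ be real analytic on $V_{r,s_0/2}\{I_*\}$, with $|\nabla^2h'|\le2M$ and $|f'|\le\epsilon'$. Let $E$ be rational, and suppose $|k\cdot\nabla h'(I_*)|\ge\alpha$ for all $k\in\Z^n\setminus E$ with $|k|\le Q$. If
\[
Q\ge C,\qquad r\le c\alpha/Q,\qquad\epsilon'\le c\alpha r/Q,
\]
there is a real analytic symplectic map $\Phi:V_{r/2,s_0/24}\{I_*\}\to V_{r,s_0/2}\{I_*\}$ with $(h'+f')\circ\Phi=h'+g+f_*$, where all harmonics of $g$ lie in $E$, and
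\[
|g|\le C\epsilon',\qquad|f_*|\le C\epsilon'e^{-cQ},\qquad|\Pi_I\Phi-I|\le CQ\epsilon'/\alpha.
\]
Here $\Pi_I$ is the projection onto the actions.
\end{lem}

Fix a cutoff $Q$. Given a constant $A$, we call $(E,r)$ a \emph{trap} for $\omega\in\R^n$ if $E$ is rational, $r>0$, and
\[
|P_E\omega|\le r,\qquad|k\cdot\omega|\ge AQr\quad\text{for all }k\in\Z^n\setminus E\text{ with }|k|\le Q.
\]

\begin{lem}\label{lem:conf}
There are $A,C_0\ge2$ and $c_0>0$, depending only on $\cM$, with the following property. Let $Q\ge C_0$ and $r\le C_0^{-1}$. On $V_{C_0r,s_0/2}\{I_*\}$, let $h'$ be regular and let $f'$ be real analytic with $|f'|\le\epsilon'\le r^2/C_0$. Suppose $(E,r)$ is a trap for some $\omega$ with $|\omega-\nabla h'(I_*)|\le r$. Then every orbit of $h'+f'$ with $I(0)=I_*$ satisfies
\[
|I(t)-I_*|<C_0r\quad\text{for}\quad|t|\le e^{c_0Q}.
\]
Moreover, on this time interval there is a curve $\tilde I$ with $|\tilde I-I|\le\sqrt{\epsilon'}$ and
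\begin{equation}\label{eq:cons}
|h'(\tilde I(t))-h'(\tilde I(0))|+|P_{E^\perp}(\tilde I(t)-\tilde I(0))|\le C\epsilon'.
\end{equation}
\end{lem}

\begin{proof}
We choose constants $\lambda\ge6$, $A$ and $C_0$, in this order. For $A$ and $C_0$ large, Lemma~\ref{lem:pos} applies with radius $\lambda r$ and $\alpha=AQr/2$, and $\Phi$ moves the actions by at most $\epsilon'/r\le\sqrt{\epsilon'}\le r$. The real image of $\Phi$ meets $\T^n\times B(I_*,3r/2)$ in a nonempty, open and relatively closed set, so it contains the initial point. Let $\tilde I(t)$ be the action along the orbit of $h'+g+f_*$ that starts at a preimage of this point.

As long as $|\tilde I(t)-I_*|<\lambda r/2$ and $|t|\le e^{c_0Q}$, we have \eqref{eq:cons}. Indeed, the energy is conserved, and $P_{E^\perp}\partial_\theta g=0$, while $|\partial_\theta f_*|\le C\epsilon'e^{-c_0Q}$. Let $v=\tilde I(t)-\tilde I(0)$. Either $|v|^2\le C\epsilon'$, or Lemma~\ref{lem:convex} gives
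\[
\tfrac m8|v|^2\le|\nabla h'(\tilde I(0))\cdot v|\le(2+2M)r|v|+C\epsilon'.
\]
In both cases $|v|\le C'r$, where $C'$ does not depend on $\lambda$, $A$ or $C_0$. With $\lambda=2C'+6$, the curve $\tilde I$ cannot reach the boundary of its domain.
\end{proof}

The constant $A$ is now fixed. Every resonance can be completed to a trap.

\begin{lem}\label{lem:sat}
Let $E_0$ be rational, $u_0>0$ and $|P_{E_0}\omega|\le u_0$. There are rational subspaces $E_0\subset\dots\subset E_p$ and numbers $u_0\le\dots\le u_p$ such that $(E_p,u_p)$ is a trap for $\omega$, and
\[
\dim E_i=\dim E_0+i,\qquad u_i|E_i|\le CQ^i\,u_0|E_0|.
\]
Moreover $E_{i+1}=E_i+\R k_i$, where $k_i\in\Z^n$, $|k_i|\le Q$ and $|k_i\cdot\omega|<AQu_i$.
\end{lem}

\begin{proof}
Suppose that $|P_{E_i}\omega|\le u_i$ and that $(E_i,u_i)$ is not a trap. Then there is $k_i\notin E_i$ as in the statement. Its component $k^\perp$ orthogonal to $E_i$ satisfies $|k^\perp|\le Q$ and $|k^\perp\cdot\omega|\le(A+1)Qu_i$. Therefore
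\[
|P_{E_{i+1}}\omega|\le u_{i+1}:=(A+2)Qu_i/|k^\perp|,\qquad|E_{i+1}|\le|E_i|\,|k^\perp|.
\]
The process stops after at most $n$ steps.
\end{proof}

\section{Normal forms along an orbit}\label{sec:levels}

Let $f$ be an $\epsilon$-perturbation, with $\epsilon$ small. For large constants $K_0$ and $L$, and for $\kappa=3^{-n-2}$, set
\[
K_j=3^jK_0,\quad\delta_j=L\kappa^j\mu,\quad\varrho_j=\frac{\delta_j}{4M},\quad\epsilon_j=\kappa^{4j}\epsilon,\quad s_j=\frac{1+2^{-j}}2s_0.
\]
Until $K_0$ and $L$ are fixed, after Lemma~\ref{lem:anylevel}, the constants $C$ do not depend on them.

A \emph{level} $j$ consists of a compact time interval $\cT_j$, possibly a point, a Hamiltonian $H_j=h_j(I)+f_j(\theta,I)$, and an orbit $(\theta_j,I_j)$ of $H_j$ defined on $\cT_j$. We require that on $V_{\varrho_j,s_j}I_j(\cT_j)$ the function $h_j$ is regular and $f_j$ is real analytic with $|f_j|\le\epsilon_j$. We write $\omega_j(t)=\nabla h_j(I_j(t))$. Level $0$ is a piece of an orbit of $H$ with actions in $B$. Further levels are built with the classical KAM step of \cite{Arn63}. We may always shrink the last interval $\cT_j$.

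\begin{lem}\label{lem:step}
Suppose that levels $0,\dots,j$ have been built, and that on a compact interval $\cT_{j+1}\subset\cT_j$ we have
\begin{equation}\label{eq:nonres}
|\hat k\cdot\omega_j(t)|\ge\delta_j\quad\text{for all }k\in\Z^n,\ 0<|k|\le K_j.
\end{equation}
Then there is a level $j+1$ on $\cT_{j+1}$ with $H_{j+1}=H_j\circ\Phi_j$. The map $\Phi_j$ is symplectic, sends the domain and the orbit of level $j+1$ into those of level $j$, and
\[
|\Pi_I\Phi_j-I|\le CL^{-2}\delta_j,\qquad|\omega_{j+1}-\omega_j|\le CL^{-2}\delta_j.
\]
\end{lem}

\begin{proof}
Let $D=I_j(\cT_{j+1})$ and $\sigma=(s_j-s_{j+1})/4=2^{-j-4}s_0$. Write $f_j=\bar f+f^{\le}+f^{>}$, where the three terms contain the harmonics with $k=0$, $0<|k|\le K_j$ and $|k|>K_j$. On $V_{\varrho_j}D$ we have $|k\cdot\nabla h_j|\ge\delta_j/2$ for $0<|k|\le K_j$. So the equation $\{h_j,\chi\}=-f^{\le}$ has a solution with $|\chi|\le C\sigma^{-n}\epsilon_j/\delta_j$ on $V_{\varrho_j,s_j-\sigma}D$. Since $2^{2n+1}\kappa^2<1$,
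\[
\eta:=\sigma^{-2n-1}\epsilon_j/\delta_j^2\le CL^{-2}.
\]
Cauchy's estimates give $|\partial_\theta\chi|\le C\eta\delta_j$ and $|\partial_I\chi|\le C\eta\sigma$ on $V_{3\varrho_j/4,s_j-2\sigma}D$. For $L$ large and $|\tau|\le1$, the flow $\phi^\tau$ of $\chi$ therefore maps $V_{\varrho_j/2,s_{j+1}}D$ into that set.

Let $\Phi_j=\phi^1$, $(\theta_{j+1},I_{j+1})=\phi^{-1}(\theta_j,I_j)$ and $h_{j+1}=h_j+\bar f$. The new domain lies in $V_{\varrho_j/2,s_{j+1}}D$. On it,
\[
f_{j+1}=f^{>}+\int_0^1\{f_j-(1-\tau)f^{\le},\chi\}\circ\phi^\tau\,d\tau,\qquad
|f_{j+1}|\le C(\sigma^{-n}e^{-K_j\sigma}+\eta)\epsilon_j.
\]
As $K_j\sigma=cK_0(3/2)^j$, the last bound is at most $\kappa^4\epsilon_j$ for all $j$, provided $K_0$ and $L$ are large. Finally, $|\nabla\bar f|\le CL^{-2}\delta_j$ and $|\nabla^2\bar f|\le CL^{-2}\kappa^{2j}$. This gives the bound on $\omega_{j+1}-\omega_j$. Summing over the levels shows that the first two derivatives of $h_{j+1}-h$ are $O(L^{-1})$, so $h_{j+1}$ is regular.
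\end{proof}

For $L$ large, it follows that on $\cT_j$
\begin{equation}\label{eq:close}
|\omega_j-\omega_i|\le CL^{-2}\delta_i\le\delta_i/2\quad(i\le j),\qquad|\omega_j-\omega|\le\mu.
\end{equation}
Also, $\Phi_0\circ\dots\circ\Phi_{j-1}$ moves the actions by at most $\mu$.

\begin{lem}\label{lem:anylevel}
Let $Q\ge C_0$ and $t_*\in\cT_j$. If $(E,r)$ is a trap for $\omega_j(t_*)$ with $\delta_j\le r\le c$, then $|I(t)-I(t_*)|\le C(r+\mu)$ for $|t-t_*|\le e^{c_0Q}$.
\end{lem}

\begin{proof}
Let $i\ge0$ be the smallest index with $C_0r\ge\varrho_{i+1}$. Then $i\le j$. The Hamiltonian $H_i$ is defined on $V_{C_0r,s_0/2}\{I_i(t_*)\}$: for $i\ge1$ this holds because $C_0r<\varrho_i$, and for $i=0$ because $r\le c$. Since $r\ge\kappa\delta_i/(4MC_0)$, for $L$ large we have $\epsilon_i\le r^2/C_0$ and $|\omega_j(t_*)-\omega_i(t_*)|\le r$. Apply Lemma~\ref{lem:conf} to $H_i$ and return to the original coordinates.
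\end{proof}

We now fix $K_0$ and $L$, depending only on $\cM$. The next two results locate a simple and a double resonance.

\begin{lem}\label{lem:simple}
Let $\cT_0=\{0\}$. Either $|I(t)-I(0)|\le C\mu$ for all $t$, or there are a level $j$ and $k\in\Z^n$ with $0<|k|\le K_j$ and $|\hat k\cdot\omega_j(0)|<\delta_j$.
\end{lem}

\begin{proof}
If the second alternative fails, all levels exist, with $\cT_j=\{0\}$. The orbit of $H_j$ through $(\theta_j,I_j)(0)$ stays in its domain for $|t|\le c\varrho_j/\epsilon_j$. During this time, $|I(t)-I(0)|\le\varrho_j+2\mu$. It remains to note that $\varrho_j/\epsilon_j\to\infty$.
\end{proof}

Let $u,v\in\Z^n\setminus\{0\}$. We say that level $j$ \emph{joins} $u$ and $v$ if $u\cdot\omega_j$ vanishes at one end of $\cT_j$, $v\cdot\omega_j$ vanishes at the other, and
\[
\max\{|\hat u\cdot\omega_j|,|\hat v\cdot\omega_j|\}>8\delta_j\quad\text{on }\cT_j.
\]
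In particular, $u$ and $v$ are then not parallel. The nested intervals in the next proof recall the proof of Sierpi\'nski's theorem that an interval has no nontrivial countable partition into closed sets.

\begin{prop}\label{prop:double}
Suppose level $0$ joins $u$ and $v$, with $|u|,|v|\le N$. Then there are a level $j$, a time $t_*\in\cT_j$, a rational plane $E$ and a number $r\ge\delta_j$ such that
\[
|P_E\omega_j(t_*)|\le r,\qquad r|E|\le C\,3^{-nj}N\mu.
\]
Moreover, $E$ lies in the span of $u$, $v$ and the integer vectors $k$ that satisfy $0<|k|\le K_j$ and $\min_{\cT_0}|\hat k\cdot\omega|\le C\mu$.
\end{prop}

\begin{proof}
Set $N_j=K_jN$. Assume that level $j$ joins two vectors $u_j,v_j$ of norm at most $N_j$, as is the case for $j=0$. Let
\[
\mathcal K=\{u_j,v_j\}\cup\{k\in\Z^n:0<|k|\le K_j\}.
\]

\emph{Case 1: there are non-parallel $k,k'\in\mathcal K$ and $t_*\in\cT_j$ such that $|\hat k\cdot\omega_j(t_*)|$ and $|\hat k'\cdot\omega_j(t_*)|$ are both at most $8\delta_j$.}
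This pair is not $\{u_j,v_j\}$, so $|k||k'|\le K_jN_j$. Let $E$ be its span. Then $|E|\le|k\wedge k'|\le K_jN_j$, and at $t_*$
\[
|k\wedge k'|\,|P_E\omega_j|=|(k'\cdot\omega_j)k-(k\cdot\omega_j)k'|\le16\delta_jK_jN_j.
\]
Take $r=\max\{\delta_j,|P_E\omega_j(t_*)|\}$. Since $\delta_jK_jN_j=LK_0^2\,3^{-nj}N\mu$, the required bounds hold, and we stop.

\emph{Case 2: there is no such pair.}
Consider the compact sets
\[
Z_k=\{t\in\cT_j:|\hat k\cdot\omega_j(t)|\le\delta_j\},\qquad k\in\mathcal K.
\]
Those that belong to non-parallel vectors are disjoint, and $Z_{u_j}$ and $Z_{v_j}$ are nonempty. Choose non-parallel $k,k'\in\mathcal K$ and times $t'\in Z_k$, $t''\in Z_{k'}$, with $t''-t'>0$ minimal. Then the interval $(t',t'')$ meets none of the sets. Hence \eqref{eq:nonres} holds on $[t',t'']$, and we build level $j+1$ there.

Replace $k$ and $k'$ by integer multiples with norms in $[N_j/2,N_j]$, choosing the signs so that $\hat k\cdot\omega_j\ge\delta_j$ and $\hat k'\cdot\omega_j\ge\delta_j$ on $[t',t'']$. By \eqref{eq:close}, the functions $X=\hat k\cdot\omega_{j+1}$ and $Y=\hat k'\cdot\omega_{j+1}$ are at least $\delta_j/2$. At $t'$ we have $X\le\frac32\delta_j$ and $Y>\frac{15}2\delta_j$, and at $t''$ the roles are reversed. So the ratio $(k\cdot\omega_{j+1})/(k'\cdot\omega_{j+1})$ goes from below $\frac25$ to above $\frac52$. Put
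\[
u_{j+1}=2k-k',\qquad v_{j+1}=k-2k'.
\]
These vectors have norm at most $N_{j+1}$, and each is orthogonal to $\omega_{j+1}$ at some time. From $2u_{j+1}-v_{j+1}=3k$ we get
\[
\max\{|\hat u_{j+1}\cdot\omega_{j+1}|,|\hat v_{j+1}\cdot\omega_{j+1}|\}\ge\frac{k\cdot\omega_{j+1}}{3N_j}\ge\frac{\delta_j}{12}>8\delta_{j+1}.
\]
Thus, after shrinking its interval, level $j+1$ joins $u_{j+1}$ and $v_{j+1}$.

Case 2 cannot occur forever. Indeed, if level $j$ joins two vectors, then $\omega_j$ varies by at least $8\delta_j$ on $\cT_j$, while $|\dot\omega_j|\le C\epsilon_j$. So the length of $\cT_0$ is at least $c\delta_j/\epsilon_j$, which bounds $j$. The last assertion follows by induction and \eqref{eq:close}, because each vector selected at a step $i$ satisfies $|\hat k\cdot\omega_i|\le8\delta_i$ at some time.
\end{proof}

\section{Stability of all orbits}\label{sec:stab}

To start the process we need the following relative version of the crossing argument of \cite{BM11}.

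\begin{lem}\label{lem:walls}
Let $W$ be $\R^n$ or a rational hyperplane. Let $\omega:[0,T]\to\R^n$ be continuous, with $|\omega(t)-\omega(0)|\le\eta/(4n)$, where $\eta=|P_W\omega(0)|$. Suppose that for some unit vector $e\in W$ and some $\gamma>0$,
\[
e\cdot\omega(0)\le-\gamma,\qquad e\cdot\omega(T)\ge0.
\]
Then there are nonzero $u,v\in W\cap\Z^n$ of norm at most $C|W|\eta/\gamma$, such that $u\cdot\omega$ and $v\cdot\omega$ both have zeros, and $\max\{|\hat u\cdot\omega|,|\hat v\cdot\omega|\}\ge c\gamma$ on $[0,T]$.
\end{lem}

\begin{proof}
There is a basis $(w_i)$ of $W$, made of integer vectors, whose Gram matrix has eigenvalues in $[|W|^2/n,|W|^2]$. For $W=\R^n$, take the standard basis $(e_i)$. Otherwise $W=p^\perp$ with $p\in\Z^n$ primitive, and $|W|=|p|$. If $p_n$, say, has the largest modulus, take $w_i=p_ne_i-p_ie_n$ for $i<n$.

Let $\xi_i=w_i\cdot\omega$, numbered so that $|\xi_1(0)|$ is the largest. Then $|W|\eta/n\le|\xi_1(0)|\le|W|\eta$, and $|\xi_i(t)-\xi_i(0)|\le|\xi_1(0)|/4$. Hence $|\xi_i/\xi_1|\le2$ on $[0,T]$. With $\lambda=\xi_1(0)/\xi_1(T)>0$, the hypothesis on $e$ gives $|P_W(\omega(0)-\lambda\omega(T))|\ge\gamma$. So for some $i\ne1$, the values of $\xi_i/\xi_1$ at $0$ and at $T$ differ by at least $c\gamma/\eta$.

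This ratio therefore takes two values $a/q$ and $(a+1)/q$, where $a,q\in\Z$ and $1\le q\le C\eta/\gamma$. Take $u=qw_i-aw_1$ and $v=u-w_1$. The lower bound follows from $|(u-v)\cdot\omega|=|\xi_1|\ge c|W|\eta$.
\end{proof}

We prove Propositions~\ref{prop:large} and~\ref{prop:small} by contradiction. In both proofs, $C$ and $c$ are independent of $C_1$, and $\mu\le\rho/C_1$. Reversing time if necessary, let $T\le e^{c_0Q}$ be the first positive time with $|I(T)-I(0)|=\rho$. For $C_1$ large, Lemma~\ref{lem:anylevel} shows that for any sequence of levels with $\cT_0\subset[0,T]$,
\begin{equation}\label{eq:star}
\text{every trap $(E,r)$ for some $\omega_j(t)$ with $r\ge\delta_j$ has }r\ge c\rho.
\end{equation}
Note also that a trap with $E=\R^n$ has $r\ge|\omega_j(t)|\ge l/2$.

\begin{proof}[Proof of Proposition~\ref{prop:large}]
By conservation of energy, $|h(I(T))-h(I(0))|\le2\epsilon$. Lemma~\ref{lem:convex} shows that Lemma~\ref{lem:walls} applies with $W=\R^n$ and $\gamma=m\rho/8$. Since $c\gamma>8\delta_0$, on a subinterval of $[0,T]$ level $0$ joins two vectors of norm at most $C/\rho$. Proposition~\ref{prop:double} and Lemma~\ref{lem:sat} give a trap $(E,r)$ for some $\omega_j(t_*)$, with
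\[
\delta_j\le r\le C\mu Q^{\dim E-2}/\rho.
\]
If $\dim E=n$, then $l/2\le r\le C/C_1$, which is false. Otherwise $r\le C/(C_1Q)\le C\rho/C_1$, contrary to \eqref{eq:star}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
\emph{Step 1: the orbit is trapped near a periodic torus.}
Lemma~\ref{lem:simple} gives a level $j$ and a rational line $E_0$ such that $\omega_*=\omega_j(0)$ satisfies $|P_{E_0}\omega_*|\le\delta_j$, and $\delta_j|E_0|\le\delta_jK_j\le C\mu$. Lemma~\ref{lem:sat} then gives a trap $(\Gamma,r)$ for $\omega_*$ with $r\ge\delta_j$ and $r|\Gamma|\le C\mu Q^{\dim\Gamma-1}$.

If $\dim\Gamma=n$, then $r\le C/C_1$. If $\dim\Gamma\le n-2$, then $r\le C\rho/C_1$. Both are impossible, so $\Gamma$ is a hyperplane. We still have a trap if we decrease $r$ to $\max\{\delta_j,|P_\Gamma\omega_*|\}$. By \eqref{eq:star}, we then have
\begin{equation}\label{eq:gamma}
r=|P_\Gamma\omega_*|\ge c\rho,\qquad r|\Gamma|\le C\mu Q^{n-2}.
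\end{equation}

\emph{Step 2: it joins two vectors of $\Gamma$.}
Choose $c_1=c_1(\cM)\le1$ with $Mc_1\rho\le r/(8n)$. Let $T'\le T$ be the first positive time with $|I(T')-I(0)|=c_1\rho$. On $[0,T']$ we have $|\omega(t)-\omega(0)|\le r/(8n)$. Since $|\omega_*-\omega(0)|\le\mu$, the number $\eta=|P_\Gamma\omega(0)|$ lies in $[r/2,2r]$.

By \eqref{eq:gamma}, Lemma~\ref{lem:conf} applies to $H$ itself, with the trap $(\Gamma,r)$. Put $w=\tilde I(T')-\tilde I(0)$, so that $|w|=c_1\rho+O(\mu)$. By \eqref{eq:cons} and Lemma~\ref{lem:convex},
\[
\nabla h(\tilde I(0))\cdot w\le-c\rho^2,\qquad\nabla h(\tilde I(T'))\cdot w\ge c\rho^2.
\]
Replacing $\tilde I$ by $I$ and $w$ by $P_\Gamma w$ changes the left sides by $O(\mu\rho)$. Thus Lemma~\ref{lem:walls} applies on $[0,T']$, with $W=\Gamma$ and $\gamma=c\rho$. On a subinterval, level $0$ joins two vectors $u,v\in\Gamma$ of norm at most
\[
N=C|\Gamma|r/\rho\le CQ/C_1\le Q.
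\]

\emph{Step 3: a smaller trap.}
Proposition~\ref{prop:double}, which builds a new sequence of levels, and Lemma~\ref{lem:sat} give a trap $(E,r')$ for some $\omega_i(t_*)$, with $t_*\in[0,T']$, $r'\ge\delta_i$ and
\begin{equation}\label{eq:second}
r'|E|\le C\,3^{-ni}N\mu Q^{\dim E-2}.
\end{equation}
Since $N\le Q$, we see as in Step 1 that $E$ is a hyperplane. Also $K_i\le Q$, for otherwise $3^{-ni}\le CQ^{-n}$ and $r'\le C\mu$, contrary to \eqref{eq:star}.

We claim that $E=\Gamma$. The vector $\omega_i(t_*)$ and the vectors $\omega(t)$, $t\in[0,T']$, are all within $r/2$ of $\omega_*$. If $\omega'$ is one of them, the trap $(\Gamma,r)$ gives the implication
\[
k\in\Z^n,\quad|k|\le Q,\quad|k\cdot\omega'|<AQr/2\quad\Longrightarrow\quad k\in\Gamma.
\]
It applies to the vectors $k$ in the last assertion of Proposition~\ref{prop:double}, since $C\mu<r$. It also applies to those added in Lemma~\ref{lem:sat}. Indeed, each of these is added to a space of dimension at most $n-2$, whose radius is at most $CN\mu Q^{n-4}\le C\rho/C_1<r/2$. Hence $E\subset\Gamma$, and the claim follows.

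Now \eqref{eq:gamma} and \eqref{eq:second} give
\[
\frac r2\le|P_\Gamma\omega_i(t_*)|\le r'\le\frac{CN\mu Q^{n-3}}{|\Gamma|}\le Cr\,\frac{\mu Q^{n-3}}\rho\le\frac{Cr}{C_1},
\]
which is a contradiction.
\end{proof}

\section{Diffusion along a simple resonance}\label{sec:diff}

We first work in rescaled variables. Let $d\ge2$, and write $\theta=(x,\varphi)$ and $I=(y,J)$, with $\varphi,J\in\R^d$. Let $\hh$ be smooth on $\R^{1+d}$, with
\[
\Lambda^{-1}\le\nabla^2\hh\le\Lambda,\qquad|\nabla^3\hh|\le\Lambda,\qquad\min\hh=-\Omega^2,\quad\Omega\ge1.
\]
Fix a width $s>0$. Until the proof of Proposition~\ref{prop:diff}, constants depend only on $d,\Lambda,s$, and $\asymp$ denotes equality up to such constant factors.

For a unit vector $\xi\in\R^d$, let $p_\xi=(y_\xi,J_\xi)$ be the point of $\{\hh\le0\}$ that maximizes $\xi\cdot J$. Then $\hh(p_\xi)=0$ and $\nabla\hh(p_\xi)=(0,\omega_\xi)$, where $\omega_\xi=|\omega_\xi|\xi$ and $|\omega_\xi|\asymp\Omega$. Moreover,
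\begin{equation}\label{eq:bilip}
|p_\xi-p_{\xi'}|\asymp\Omega|\xi-\xi'|.
\end{equation}
The lower bound follows from $|\omega_\xi-\omega_{\xi'}|\le C|p_\xi-p_{\xi'}|$. For the upper bound, convexity gives $\Omega\,\xi\cdot(J_\xi-J_{\xi'})\ge c|p_\xi-p_{\xi'}|^2$, and we add the symmetric inequality.

\begin{prop}\label{prop:model}
Let $Q$ be large enough, $Q^{-1}\le\lambda\le1$ and $\lambda\Omega\le Q^{d-1}$. There are a real trigonometric polynomial $U$, with $|U|\le C$ on the strip of width $s$, and a zero-energy orbit of $\hh(I)-U(\theta)$ such that, for some $0<T\le e^{CQ}$,
\[
|I(0)-p_{e_d}|\le C\lambda\Omega+C,\qquad|I(T)-I(0)|\ge c\lambda\Omega-C.
\]
\end{prop}

The hypotheses imply $\Omega\le Q^d$. After a translation of the actions, we may assume that $\hh$ is minimal at $0$, so that $|p_\xi|\le C\Omega$.

\subsection{The path of frequencies}
As in \cite{Zha11}, the orbit will follow a specially chosen path. Ours is a segment with a badly approximable direction. Put $q=d-1$, and let $\alpha\in\R^q$ be the unit vector in the direction $(1,2^{1/q},\dots,2^{(q-1)/q})$. For $\tau\in[0,1]$, let $\xi(\tau)$ be the unit vector in the direction $((1+\tau)\lambda\alpha,1)$.

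\begin{lem}\label{lem:path}
For each $\tau$, there are $d$ linearly independent $k\in\Z^d$ with $|k|\le CQ$ and $|k\cdot\omega_{\xi(\tau)}|\le CQ$.
\end{lem}

\begin{proof}
Taking norms in $\mathbb Q(2^{1/q})$ gives $|k\cdot\alpha|\ge c|k|^{1-q}$ for $k\in\Z^q\setminus\{0\}$. So the convex body $\{z\in\R^q:|z|\le Q,\ |z\cdot\alpha|\le Q^{1-q}\}$ has first minimum at least $c$. Its volume is $\asymp1$. By Minkowski's second theorem, there are independent $k_1,\dots,k_q\in\Z^q$ with $|k_i|\le CQ$ and $|k_i\cdot\alpha|\le CQ^{1-q}$.

Round the coordinates of $-\alpha/((1+\tau)\lambda)$ in this basis to integers. This gives $k'\in\Z^q$ with $|k'|\le CQ$ and $|(1+\tau)\lambda\,k'\cdot\alpha+1|\le C\lambda Q^{1-q}$. Each of the vectors $k=(k_i,0)$ and $k=(k',1)$ satisfies $|k\cdot\xi(\tau)|\le C\lambda Q^{2-d}\le CQ/\Omega$.
\end{proof}

\subsection{The perturbation}
Let $\sigma(x)=|\sin(x/2)|$. Define $z_\xi(x)\ge0$ by $\hh(y_\xi+z_\xi(x),J_\xi)=1-\cos x=2\sigma^2$, and set
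\[
\pi_\xi(x)=(y_\xi+z_\xi(x),J_\xi),\qquad w_\xi(x)=\nabla\hh(\pi_\xi(x))=(\beta_\xi(x),\gamma_\xi(x))\in\R\times\R^d.
\]
By Taylor's formula, $\hh(y_\xi+z,J_\xi)=a_0z^2$ and $\partial_y\hh(y_\xi+z,J_\xi)=a_1z$, where $a_0,a_1\asymp1$ are $C$-Lipschitz functions of $(z,p_\xi)$. Thus $z_\xi$ solves $z\sqrt{a_0}=\sqrt2\,\sigma$, the left side of which has $z$-derivative $a_1/(2\sqrt{a_0})\asymp1$. Also $\beta_\xi=\sqrt2\,\sigma a_1/\sqrt{a_0}$. Together with \eqref{eq:bilip}, this shows the following:
\begin{itemize}
\item $z_\xi\le C$, $\beta_\xi\asymp\sigma$, $|\gamma_\xi-\omega_\xi|\le C$, and $w_\xi$ is $C$-Lipschitz in $x$;
\item $z_\xi$, $\beta_\xi/\sigma$ and $\gamma_\xi$ are $C\Omega$-Lipschitz in $\xi$.
\end{itemize}
Let $(X_\xi(t),\psi_\xi(t))$ be the solution of $\dot\theta=w_\xi(x)$ with initial value $(\pi,0)$. It is a homoclinic orbit of $\hh-(1-\cos x)$, and $\sigma(X_\xi(t))\le Ce^{-c|t|}$.

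We will take
\[
U=(1-\cos x)(1+\nu G(x,\varphi)),\qquad \nu=e^{-CQ},
\]
where $G$ is a real trigonometric polynomial of degree at most $CQ$ with coefficients bounded by $C$. The constant in $\nu$ is chosen so that $\nu|G|\le\frac12$ on the strip of width $s$. On the real torus, $|G|+|\nabla G|\le Q^C$, $U\ge0$ and $|\nabla U|\le C$. Since $Q$ is large, any fixed power of $Q$ is negligible compared with any fixed positive power of $1/\nu$.

Define the Melnikov potential $\cL_\xi=\cL_\xi^++\cL_\xi^-$ by
\[
\cL_\xi^\pm(\varphi)=\int_{\R_\pm}(1-\cos X_\xi)\,G(X_\xi,\varphi+\psi_\xi)\,dt.
\]
With $x$ as the variable of integration,
\[
\cL_\xi(\varphi)=\int_0^{2\pi}\frac{2\sigma^2}{\beta_\xi}\,G(x,\varphi+\Psi_\xi(x))\,dx,\qquad\Psi_\xi(x)=\int_\pi^x\frac{\gamma_\xi}{\beta_\xi},
\]
and $\cL^\pm_\xi$ are the two halves of this integral. We have $|\Psi_\xi-\Psi_{\xi'}|\le C\Omega^2(1+|\log\sigma|)|\xi-\xi'|$. Hence $\cL^\pm_\xi$ are $Q^C$-Lipschitz in $\xi$, uniformly in $\varphi$ and $G$.

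The next lemma is a quantitative genericity statement, in the spirit of \cite{BC08}.

\begin{lem}\label{lem:window}
One can choose $G$ so that for every $\tau\in[0,1]$ there is a closed parallelepiped $\cW_\tau\subset\R^d$ with the following properties. It has diameter at most $Q^C$, it contains a minimum point $\varphi_\tau$ of $\cL_{\xi(\tau)}$, and $\cL_{\xi(\tau)}\ge\min\cL_{\xi(\tau)}+Q^{-C}$ on $\partial\cW_\tau$.
\end{lem}

\begin{proof}
Let $F$ be the Fej\'er kernel of degree $N$, centered at $\pi$ and with integral one. Put
\[
G=F(x)\sum_k\operatorname{Re}(g_ke^{ik\cdot\varphi}).
\]
The sum is over one vector from each pair $\pm k$ with $0<|k|\le CQ$, and the $g_k$ are independent and uniformly distributed in the unit disc. Then $\cL_\xi=\sum_k\operatorname{Re}(g_kc_ke^{ik\cdot\varphi})$, where
\[
c_k=\int_0^{2\pi}F\phi\,dx,\qquad\phi=\frac{2\sigma^2}{\beta_\xi}e^{ik\cdot\Psi_\xi}.
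\]
Let $\xi=\xi(\tau)$, and let $k$ be one of the vectors of Lemma~\ref{lem:path}. Then $|k\cdot\gamma_\xi|\le CQ$. So $\phi$ is $CQ$-Lipschitz on $[\pi/2,3\pi/2]$, while $|\phi|\le C$ and $\phi(\pi)\ge c$. The mass of $F$ outside $[\pi-t,\pi+t]$ is at most $C/(Nt)$, whence $|c_k-\phi(\pi)|\le CQt+C/(Nt)$. Taking $t=c/Q$ and $N=\lceil CQ\rceil$, we obtain $|c_k|\ge c$.

For $\psi\in\T$, let $m_k(\psi)$ be the minimum of $\cL_\xi$ on the set $\{k\cdot\varphi\equiv\psi\bmod2\pi\}$. It equals $\operatorname{Re}(g_kc_ke^{i\psi})$ plus a function that does not depend on $g_k$. If the oscillation of $m_k$ is at most $3\eta$, then its first Fourier coefficient has modulus at most $3\eta$. Given the other coefficients of $G$, this confines $g_k$ to a disc of radius $C\eta$. The probability of this event is therefore at most $C\eta^2$.

Choose $Q^C/\eta$ equally spaced parameters $\tau'$, so that each $\cL_{\xi(\tau)}$ is uniformly within $\eta$ of some $\cL_{\xi(\tau')}$. Fix $d$ vectors from Lemma~\ref{lem:path} for each $\tau'$. The union of all the corresponding events has probability at most $Q^C\eta$. This is less than one if $\eta$ is a suitable negative power of $Q$, and we choose $G$ outside the union.

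For every $\tau$, we then have independent integer vectors $k_1,\dots,k_d$ of norm at most $CQ$, and phases $\psi_1,\dots,\psi_d$, such that $\cL_{\xi(\tau)}\ge\min\cL_{\xi(\tau)}+\eta$ on all the hyperplanes $k_i\cdot\varphi\equiv\psi_i\bmod2\pi$. These cut $\R^d$ into parallelepipeds, of diameter at most $CQ^{d-1}$ by Cramer's rule. Take one that contains a minimum point.
\end{proof}

\subsection{The orbit}
We use the variational method of \cite{Bes96}; see also \cite{BBB03}. Let $\hh^*$ be the Legendre transform of $\hh$, so that $\hh^*(v)\ge\Omega^2+c|v|^2$. Let $S(\varphi,\varphi')$ be the infimum of the action $\int(\hh^*(\dot\theta)+U(\theta))\,dt$ over all curves in $\R^{1+d}$ from $(\pi,\varphi)$ to $(3\pi,\varphi')$, of any duration.

The duration of a curve is at most its action, so the infimum is attained, by Tonelli's theorem. Since the duration is free, minimizers are zero-energy orbits, with $I=\nabla\hh^*(\dot\theta)$. Adding short segments at the ends shows that $S$ is continuous. Put $Y_\xi=\int_0^{2\pi}(y_\xi+z_\xi)\,dx$.

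\begin{lem}\label{lem:action}
Let $\Delta=\varphi'-\varphi$ satisfy $|\Delta|\ge\nu^{-2}$, and let $\xi=\Delta/|\Delta|$. Then
\[
S(\varphi,\varphi')=J_\xi\cdot\Delta+Y_\xi+\nu\cL^+_\xi(\varphi)+\nu\cL^-_\xi(\varphi')+O(\nu^{1+c}).
\]
Along every minimizer, $|\dot\theta-w_\xi(x)|\le\nu^{1/4}$, and hence $|I-p_\xi|\le C$.
\end{lem}

\begin{proof}
Since $\hh(\pi_\xi(x))=1-\cos x$, the action of any curve with these endpoints equals $J_\xi\cdot\Delta+Y_\xi+\cE+\nu\cG$, where
\begin{gather*}
\cE=\int\big(\hh^*(\dot\theta)+\hh(\pi_\xi(x))-\pi_\xi(x)\cdot\dot\theta\big)\,dt\asymp\int|\dot\theta-w_\xi(x)|^2\,dt,\\
\cG=\int(1-\cos x)\,G\,dt.
\end{gather*}

\emph{Upper bound.} Follow $(X_\xi,\varphi+\psi_\xi)$ forward from $(\pi,\varphi)$ for a time $C\log(1/\nu)$, so that $x$ comes within $\nu$ of $2\pi$. Then move $x$ linearly to $2\pi$ in unit time, with $\dot\varphi=\gamma_\xi(x)$. Do the same backward from $(3\pi,\varphi')$, using $(2\pi+X_\xi,\varphi'+\psi_\xi)$. The two points so obtained differ by $\Delta+O(Q^C)$. Join them inside $\{x=2\pi\}$, at constant velocity, in time $t_1=|\Delta|/|\omega_\xi|$. This velocity is $\omega_\xi+O(Q^C/t_1)$. The resulting curve has
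\[
\cE\le Q^C\nu^2,\qquad\cG=\cL^+_\xi(\varphi)+\cL^-_\xi(\varphi')+O(Q^C\nu^2).
\]

\emph{Lower bound.} Take a minimizer, of duration $T$. By the upper bound, $\cE+\nu\cG\le Q^C\nu$. Integrating $\beta_\xi^2\le2\beta_\xi\dot x+(\dot x-\beta_\xi)^2$ gives, for $t<t'$,
\begin{equation}\label{eq:bog}
c\int_t^{t'}(1-\cos x)\le2\int_{x(t)}^{x(t')}\beta_\xi\,dx+C\cE.
\end{equation}
In particular $|\cG|\le Q^C(1+\cE)$, and so $\cE\le Q^C\nu$. From $|\Delta|\le C\Omega T+C\sqrt{T\cE}$ we get $T\ge\nu^{-1}$.

The function $e=\dot\theta-w_\xi(x)$ satisfies $|\dot e|\le C(1+|e|)$ almost everywhere, because $|\ddot\theta|\le C$ and $w_\xi$ is Lipschitz. If $|e|>\nu^{1/4}$ at some time, then $|e|\ge\nu^{1/4}/2$ during a time $c\nu^{1/4}$. This would give $\cE\ge c\nu^{3/4}$, which is false. So $|e|\le\nu^{1/4}$.

By Gronwall's inequality, on the initial and final time intervals of length $c\log(1/\nu)$ the minimizer is $C\nu^{1/8}$-close to the two homoclinic pieces used above. These intervals contribute $\cL^+_\xi(\varphi)+\cL^-_\xi(\varphi')+O(Q^C\nu^c)$ to $\cG$. At both ends of the remaining interval $x=2\pi+O(\nu^c)$, so by \eqref{eq:bog} it contributes $O(Q^C\nu^c)$. Since $\cE\ge0$, the lower bound follows.
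\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Let $N=\lceil\nu^{-2}\rceil$. For $0\le i\le N$, put $\xi_i=\xi(i/N)$ and $J_i=J_{\xi_i}$. Translate each pair $(\cW_{i/N},\varphi_{i/N})$ by an element of $2\pi\Z^d$ to a pair $(\cW^i,\varphi^i_*)$, in such a way that
\[
\varphi^{i+1}_*-\varphi^i_*=\nu^{-3}\xi_i+O(1).
\]
Minimize $\sum_{i<N}S(\varphi^i,\varphi^{i+1})$ over $\varphi^i\in\cW^i$. We claim that at a minimum, $\varphi^i$ is interior to $\cW^i$ for $0<i<N$.

For any admissible points, $\Delta=\varphi^{i+1}-\varphi^i=\nu^{-3}\xi_i+O(Q^C)$. Its direction $\xi$ is within $Q^C\nu^3$ of $\xi_i$, and within $C\nu^2$ of $\xi_{i+1}$. The maximizing properties of $p_\xi$ and $p_{\xi_i}$ give
\[
0\le(J_\xi-J_i)\cdot\Delta\le(J_\xi-J_i)\cdot(\Delta-\nu^{-3}\xi_i)\le Q^C\nu^3.
\]
By Lemma~\ref{lem:action} and the Lipschitz bounds in $\xi$,
\[
S(\varphi^i,\varphi^{i+1})=J_i\cdot\Delta+Y_{\xi_i}+\nu\cL^+_{\xi_i}(\varphi^i)+\nu\cL^-_{\xi_{i+1}}(\varphi^{i+1})+O(\nu^{1+c}).
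\]
So, as a function of $\varphi^i$ alone, the sum equals a constant plus
\[
(J_{i-1}-J_i)\cdot\varphi^i+\nu\cL_{\xi_i}(\varphi^i)+O(\nu^{1+c}).
\]
The first term oscillates by at most $Q^C\nu^2$ on $\cW^i$. By Lemma~\ref{lem:window}, moving $\varphi^i$ from the boundary to $\varphi^i_*$ decreases the sum. This proves the claim.

Concatenate minimizers from $((2i+1)\pi,\varphi^i)$ to $((2i+3)\pi,\varphi^{i+1})$. By Lemma~\ref{lem:action}, $\dot x\ge c$ on both sides of each junction. A small variation supported near the $i$-th junction therefore still meets $\{x=(2i+1)\pi\}$ inside $\cW^i$, and cannot decrease the action. Hence the concatenation is a zero-energy orbit.

Its duration is at most its action, which is at most $Q^C\nu^{-5}\le e^{CQ}$. It starts within $C$ of $p_{\xi(0)}$ and ends within $C$ of $p_{\xi(1)}$. Since $|\xi(0)-e_d|\le\lambda$ and $|\xi(1)-\xi(0)|\asymp\lambda$, the proposition follows from \eqref{eq:bilip}.
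\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diff}]
Constants now depend on $h$ and $\cM$. By quasi-convexity, $I\mapsto\nabla h/|\nabla h|$ is a submersion onto an open subset of the sphere. So $\nabla h$ is parallel to an integer vector at some point of $B(0,R/4)$. We translate this point to $0$, apply a symplectic change of coordinates given by a matrix of $GL(n,\Z)$, and subtract a constant from $h$. We may then assume that $h(0)=0$ and that $\nabla h(0)$ is a positive multiple of $e_n$. The original strip of width $s_0$ lies in a strip of some width $s$ in the new angles.

For a large constant $\chi$, the function $h+\chi h^2$ has a positive definite Hessian at $0$. Cutting off its Taylor remainder of order three, we get a smooth function $\tilde h$ on $\R^n$ that agrees with it near $0$, and satisfies $\Lambda^{-1}\le\nabla^2\tilde h\le\Lambda$ and $|\nabla^3\tilde h|\le\Lambda$.

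In case (a), we apply Proposition~\ref{prop:model} with
\[
d=n-1,\qquad\hh(p)=\mu^{-2}\tilde h(\mu p),\qquad\Omega\asymp\mu^{-1},\qquad\lambda=\rho,
\]
and with $CQ$ in place of $Q$. Here $p_{e_d}=0$.

In case (b), note that the function $I_n\mapsto\min\tilde h(\cdot,I_n)$ vanishes at $0$ and has a positive derivative there. Fix $I_n=O(\rho^2)$ at which it equals $-\rho^2$. The set $\{\tilde h(\cdot,I_n)\le0\}$ is then within $C\rho$ of the origin. We apply Proposition~\ref{prop:model} with
\[
d=n-2,\qquad\hh(p)=\mu^{-2}\tilde h(\mu p,I_n),\qquad\Omega=\rho/\mu,\qquad\lambda=1,
\]
and regard $U$ as a function on $\T^n$ that does not depend on $\theta_n$. Thus $I_n$ is conserved.

In both cases $\lambda\Omega\asymp\rho/\mu$ is large. Undoing the rescaling gives a zero-energy orbit of $\tilde h-\epsilon U$ that starts within $C\rho$ of the origin, and drifts by $c\rho$ within a time $\mu^{-1}e^{CQ}$. We stop it when the drift first equals $c\rho$, so that it stays where $\tilde h=h+\chi h^2$.

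Finally, let $f(\theta)$ be the small solution of $-f+\chi f^2=\epsilon U$. It is real analytic, with $|f|\le C\epsilon$ on the strip. Near $I=0$,
\[
\tilde h-\epsilon U=(h+f)\big(1+\chi(h-f)\big),
\]
and the last factor lies in $[\frac12,2]$. So our orbit is an orbit of $h+f$, up to a change of time that at most doubles its duration.
\end{proof}

\end{document}
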